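\documentclass[a4paper,10pt]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
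\newcommand{\Epar}{\mathcal{E}_{\mathrm{par}}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\pri}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\hU}{\widehat{U}}
\newcommand{\h}{\mathrm{H}}
\newcommand{\hc}{\mathrm{H}^1_{\mathrm{c}}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\BC}{\mathrm{BC}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}

\title{Classical families of Bianchi modular forms:\\ non-ordinary rigidity and base-change for almost all primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Barrera Salazar and Williams, extending a conjecture of Calegari and Mazur, predicted that every non-ordinary $p$-adic family of Bianchi modular forms with dense classical points is a twist of a base-change family. For any imaginary quadratic field and any tame level, we prove this for a set of split primes $p$ of density one, for all families whose residual representation is absolutely irreducible, and is reducible and very generic above $p$. There are two steps. (1) Potential theory on the family forces the Hecke eigenvalues at the two primes above $p$ to satisfy an exact relation. (2) Completed homology at one auxiliary prime produces finitely many Bianchi forms, independent of $p$, such that every Hecke relation holding for sufficiently many genuine forms holds for one of them.
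\end{abstract}

\tableofcontents

\section{Introduction}

Let $K$ be an imaginary quadratic field. Bianchi cusp forms exist only in parallel weight, whereas cuspidal $p$-adic families lie over curves in a two-dimensional weight space. A family therefore has no evident reason to contain many classical forms. Two constructions give families that do: twists of base-change from $\Q$, and induction from CM fields. Calegari and Mazur \cite{CM} conjectured that these account for all the ordinary examples.

In \cite{BW}, Barrera Salazar and Williams collected the finite slope families of parallel weight into a curve $\Epar$, showed that classical points are dense in it, and built three-variable $p$-adic $L$-functions over it near non-critical points. As CM families are ordinary, they were led to the following.

\begin{conjecture}[{\cite[\S5.3]{BW}}]\label{conj}
Every non-ordinary irreducible component $\cI$ of $\Epar$ is a twist of base-change.
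\end{conjecture}

We take the conclusion to mean that there are an irreducible component $\cJ$ of a Coleman--Mazur eigencurve and a finite order Hecke character $\varphi$ of $K$ such that $\cI$ and $\BC(\cJ)\otimes\varphi$ carry the same Hecke eigensystems, away from finitely many primes not dividing $p$.

The published evidence known to us is of two kinds. Particular ordinary families have been shown to contain only finitely many classical points \cite{CM,Serban}, and computations suggest that forms arising neither from base-change nor from CM are very rare \cite{FGT}.

\subsection{Our results}

Let $p\mathcal{O}_K=\pri_1\pri_2$ be split. We say a component of $\Epar$ is \emph{very generic} if its residual Galois representation is absolutely irreducible and if, at each $\pri_i$, it is reducible with inertial characters $\omega^{a+b+1}$ and $\omega^b$, where $2\le a\le p-5$. Here $\omega$ is the mod $p$ cyclotomic character, and $a,b$ may depend on $i$. The local condition is that of the ghost theorem \cite{LTXZ2}.

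\begin{thmintro}\label{thmA}
Fix $K$ and an ideal $\n\subset\mathcal{O}_K$. For all split primes $p$ outside a set of density zero, every non-ordinary very generic irreducible component of the parallel weight eigenvariety of tame level $\n$ (and Iwahori level at $p$) is a twist of base-change.
\end{thmintro}

Nothing is assumed about Selmer groups, $p$-adic regulators or Leopoldt-type conjectures. The residual representation is not assumed to be a base-change, and there is no bound on weights or slopes.

The exceptional set has a concrete description. If $\pi$ is a Bianchi form with Hecke roots $\alpha,\beta$ at a good prime $\q$, put $t_\q(\pi)=\alpha/\beta+\beta/\alpha$. Call $\pi$ \emph{genuine} if it is neither CM nor a twist of a base-change. We find genuine forms $\pi_1,\dots,\pi_r$ of level $\n$ such that, apart from finitely many, every exceptional prime satisfies $t_{\pri_1}(\pi_j)=t_{\pri_2}(\pi_j)$ for some $j$.

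\begin{remark}
We do not prove Conj.\ \ref{conj} in full. We say nothing about non-split primes or other residual representations, nor about the ordinary conjecture of \cite{CM}. We expect the exceptional set to contain only the small primes and bad primes that we discard. Indeed, \S\ref{sec:proofA} shows that if the number of genuine forms of level $\n$ and weight at most $X$ is $O(X)$, then the conclusion of Thm.\ \ref{thmA} holds for every split $p\geq 11$ prime to $\n$.
\end{remark}

\subsection{Hecke relations with many solutions}

The global input does not involve $p$. In \S\ref{sec:thmB} we fix a finite set $S_0$ of rational primes, depending on $K$ and $\n$, and put $\TT=\Q[t_\q:\q\nmid S_0]$. We identify two forms of the same weight if they give the same character of $\TT$. For a set $\cS$ of forms of level $\n$, let $m_k(\cS)$ be the number of its members of weight $(k,k)$. We say $\cS$ is \emph{thick} if
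\[
\limsup_{X\to\infty}\ \frac1X\sum_{k\le X}m_k(\cS)=\infty .
\]

\begin{thmintro}\label{thmB}
Every set $\cS$ of forms of level $\n$ has a finite subset $\cS_0$ with the following property. If $T\in\TT$ vanishes on a thick subset of $\cS$, then $T$ vanishes at some member of $\cS_0$.
\end{thmintro}

The proof builds on Fu's sharp bound for the dimension of Bianchi cusp forms \cite{Fu}, which in turn uses the microlocalisation of Ardakov and Wadsley \cite{AW13,AW14}. We take from Fu the faithfulness theorem (F1) below, and the idea of counting algebraic quotients with the Poincar\'e--Birkhoff--Witt filtration. What we add is to treat all parallel weights together. This gives a module of dimension at most $4$, whose multiplicity is a finite, additive measure on the sets cut out by Hecke relations.

\subsection{The geometry of a non-ordinary component}

The relation to which we apply Thm.\ \ref{thmB} is $t_{\pri_1}=t_{\pri_2}$. Let $\alpha_i$ be the $U_{\pri_i}$-eigenvalue, viewed as a function on $\Epar$. The local step is as follows.

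\begin{thmintro}\label{thmC}
Let $p\geq11$ be split and prime to $\n$, and let $\cI$ be a non-ordinary very generic component of $\Epar$. Then $\alpha_1/\alpha_2$ is a constant root of unity on $\cI$, the slope is unbounded on $\cI$, and $t_{\pri_1}=t_{\pri_2}$ at each classical point of $\cI$ that is unramified at $p$.
\end{thmintro}

We rely on the ghost conjecture of Bergdall and Pollack \cite{BP}, in the local form proved by Liu, Truong, Xiao and Zhao \cite{LTXZ1,LTXZ2}. They use it to control the components of the Coleman--Mazur eigencurve. For us it describes how each of the two slopes moves along $\cI$. In \S\ref{sec:slopes} we show that the two slopes must be close to each other. Then $\cI$ has many points that are Steinberg at both primes, and a bounded function $c_2\alpha_1^2-c_1\alpha_2^2$ vanishes at all of them. In \S\ref{sec:rigidity} we show that a non-zero bounded function cannot have so many zeros. This is a non-archimedean analogue of the Blaschke condition, on a curve of infinite degree over weight space. Wang \cite{Wang} has recently treated non-generic cases of the ghost theorem; we have not tried to incorporate them.

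\section{Bianchi forms, the eigenvariety and ghost series}

We fix embeddings of $\overline\Q$ into $\C$ and each $\overline\Q_\ell$, and write $v$ for the valuation on $\C_p$ with $v(p)=1$. Let $V_k=\mathrm{Sym}^k$, and let $c$ be the non-trivial automorphism of $K$.

\subsection{Bianchi forms and base-change}\label{sec:forms}

A \emph{form of weight $k$ and level $\n$} is the automorphic representation $\pi$ generated by a cuspidal eigenform of weight $(k,k)$ and level $U_1(\n)$, where $k\geq1$. We normalise Hecke operators as in \cite[\S2]{BW}. We say $\pi$ is \emph{CM} if it has a non-trivial self-twist. It is \emph{genuine} if it is not CM and $\pi^c$ is not a twist of $\pi$.

This agrees with the introduction. If $\pi$ is not CM and $\pi^c\cong\pi\otimes\psi$, then $\psi=\varphi^c/\varphi$ for a Hecke character $\varphi$, by \cite{LR}. As $\psi$ has finite order, we may choose $\varphi$ of finite order. Then $\pi\otimes\varphi^{-1}$ is the base-change of a classical newform of weight $k+2$, by \cite{Lan}.

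The $\ell$-adic representation $\rho_\pi$ attached to $\pi$ is de Rham above $\ell$, with Hodge--Tate weights $0$ and $k+1$. At a place above $\ell$ where $\pi$ is unramified it is crystalline, and its Frobenius eigenvalues are the Hecke roots \cite[\S1.2]{AHTW}. It is irreducible: otherwise it would be a sum of algebraic Hecke characters, contradicting cuspidality.

\begin{lemma}\label{lem:density}
If $\pi$ is genuine, the split primes $p$ with $t_{\pri_1}(\pi)=t_{\pri_2}(\pi)$ have density zero.
\end{lemma}

\begin{proof}
The representation $\rho=\rho_\pi$ is irreducible, is not induced, and has distinct Hodge--Tate weights. So its projective image is Zariski-dense in $\PGL_2$. By Goursat's lemma, the projective image of $(\rho,\rho^c)$ is dense either in $\PGL_2\times\PGL_2$ or in the graph of an inner automorphism. The second case makes $\pi^c$ a twist of $\pi$. In the first case, the equation $\mathrm{tr}\Ad\rho=\mathrm{tr}\Ad\rho^c$ cuts out a closed set of Haar measure zero in the image. We conclude by the Chebotarev theorem \cite{Serre}.
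\end{proof}

\subsection{The parallel weight eigenvariety}

Let $p\nmid\n$ be split. Let $Y$ be the Bianchi locally symmetric space of level $U_1(\n)$ away from $p$ and Iwahori level at $p$. Let $\Epar$ be the eigenvariety of \cite[\S5]{BW}, built from $\hc(Y,\cD_\Sigma)$, where $\cD_\Sigma$ denotes locally analytic distributions over an affinoid $\Sigma$ in the parallel weight line. Components are taken over a sufficiently large finite extension of $\Q_p$. Put $s_i=v(\alpha_i)\geq0$. We use the following facts from \cite[\S\S4--5]{BW} and \cite[Thm.\ 8.7]{BW19}.

\begin{itemize}
\item[(E1)] $\Epar$ is a reduced curve. The weight and $\alpha_1\alpha_2$ define a finite map onto a Fredholm hypersurface.
\item[(E2)] A point of weight $k\geq1$ with $s_1,s_2<k+1$ is classical, and its generalised eigenspace in overconvergent cohomology is the classical one. Such points are Zariski-dense in each component.
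\item[(E3)] For a slope-adapted pair $(\Sigma,h)$, the module $\cM=\hc(Y,\cD_\Sigma)^{\le h}$ is finite projective over $\mathcal{O}(\Sigma)$. Its fibre at a weight $\lambda$ embeds Hecke-equivariantly into $\hc(Y,\cD_\lambda)$.
\end{itemize}

A component $\cI$ lies over one open unit disc $\DD$ in weight space, with coordinate $w=\lambda(\exp p)-1$. The non-negative integer weights in $\DD$ are $k=k_0+(p-1)\kappa$ for $\kappa\geq0$, where $0\le k_0\le p-2$. Whenever $k$ and $\kappa$ appear together they are related in this way. Their coordinates $w_\kappa=\exp(pk)-1$ satisfy
\begin{equation}\label{eq:distance}
v(w_\kappa)\geq1,\qquad v(w_\kappa-w_{\kappa'})=1+v(\kappa-\kappa').
\end{equation}

The tame nebentypus is constant on $\cI$. So there are roots of unity $c_1,c_2$ such that the following holds at each cuspidal classical point of weight $k$. Either $\pi_{\pri_i}$ is unramified, and $\alpha_i$ is one of two Hecke roots with product $c_ip^{k+1}$; or $\pi_{\pri_i}$ is an unramified twist of the Steinberg representation, and $\alpha_i^2=c_ip^k$.

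\subsection{Ghost series}\label{sec:ghost}

Let $p\geq11$ and let $\cI$ be very generic. To the residual representation at $\pri_i$ and the disc $\DD$, \cite{LTXZ1} attaches a ghost series $\sum_{n\geq0}g_n(w)Z^n$, where
\[
g_n(w)=\prod_{\kappa\geq0}(w-w_\kappa)^{\mu_n(\kappa)},\qquad \mu_n(\kappa)=\max\big(0,\min(n-a_\kappa,\,b_\kappa-n)\big).
\]
In their notation, $a_\kappa=d^{\mathrm{ur}}_{k+2}$ and $b_\kappa=d^{\mathrm{Iw}}_{k+2}-d^{\mathrm{ur}}_{k+2}$. Write $y_n(w)=v(g_n(w))$, and let $\sigma_1(w)\le\sigma_2(w)\le\cdots$ be the slopes, with multiplicity, of the lower convex hull of the points $(n,y_n(w))$. We quote four results.

\begin{itemize}
\item[(G1)] \cite[\S4]{LTXZ1} The sequences $a_\kappa$ and $b_\kappa$ are non-decreasing, $a_\kappa=2\kappa/(p+1)+O(1)$, and $a_\kappa+b_\kappa-2\kappa$ is a constant even integer.
\item[(G2)] \cite[Prop.\ 4.18(4)]{LTXZ1} Let $y_n^0$ be the valuation at $w_\kappa$ of $g_n(w)/(w-w_\kappa)^{\mu_n(\kappa)}$. For $a_\kappa\le n\le b_\kappa$, the quantity $y_n^0-kn/2$ is invariant under $n\mapsto a_\kappa+b_\kappa-n$.
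\item[(G3)] \cite[\S7]{LTXZ2} Consider a point of the trianguline deformation space of the local residual representation, with first parameter normalised to be unramified, and with weight $w\in\DD$ different from all the $w_\kappa$. If its slope is positive, then it is one of the $\sigma_n(w)$.
\item[(G4)] \cite[\S1, Application B]{LTXZ2} For a crystalline lift with Hodge--Tate weights $0$ and $k+1$, the trace of Frobenius has valuation at most $(k+1)/(p+1)$.
\end{itemize}

The Galois pseudocharacter on $\cI$ is residually absolutely irreducible. It therefore comes from a deformation, and together with $\alpha_i$ it defines a map from $\cI$ to the product of the local framed deformation space and the space of parameters. A Zariski-dense set of classical points is crystalline with a regular non-critical refinement, so lands in the trianguline variety. That variety is closed, so (G3) applies at all points of $\cI$.

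\section{Completed homology and Hecke relations}

\subsection{Completed enveloping algebras}

Let $\ell$ be an odd prime and $r\in\{1,2\}$. Let $\g=\mathfrak{sl}_2(\Z_\ell)^r$, let $G$ be the product of $r$ copies of the first congruence subgroup of $\SL_2(\Z_\ell)$, and put $\Lambda=\Z_\ell[[G]][1/\ell]$. Let $\hU^\circ$ be the $\ell$-adic completion of $U(\g)$, and $\hU=\hU^\circ[1/\ell]$. These rings are Noetherian. There is a map $\Lambda\to\hU$ compatible with their actions on algebraic representations. Write $\Delta_i$ for the Casimir elements. We use two theorems from \cite[\S1]{Fu}; the first also follows from \cite{AW14}.

\begin{itemize}
\item[(F1)] For any $\lambda_i\in\Z_\ell$, the map $\Lambda\to\hU/(\Delta_i-\lambda_i)_i$ is injective.
\item[(F2)] Let $M$ be a finitely generated $\Lambda$-module of rank $d$. Then $\dim\Hom_\Lambda(M,\boxtimes_iV_{k_i})$ differs from $d\prod_i(k_i+1)$ by $O(1)$ if $r=1$, and by $O(k_1+k_2+1)$ if $r=2$.
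\end{itemize}

Let $N$ be a finitely generated $\hU$-module, and $N^\circ$ a finitely generated $\hU^\circ$-lattice in it. A choice of generators and the PBW filtration give a filtration $F_\bullet$ on $N^\circ/\ell$. For large $j$, the function $\dim F_j$ is a polynomial in $j$, of some degree $d(N)$. If $d(N)\le d$, let $e_d(N)\in\Z_{\geq0}$ be $d!$ times the coefficient of $j^d$.

These invariants do not depend on the lattice (compare \cite[\S3]{AW13}). Indeed, it suffices to compare lattices $\ell N^\circ\subset N'\subset N^\circ$, whose reductions have two-step filtrations with the same graded pieces. Taking induced lattices, we see that $e_d$ is additive in short exact sequences of modules of dimension at most $d$.

\begin{lemma}\label{lem:dim}
Let $\cA=\hU/(\Delta_1-\Delta_2)$ if $r=2$, and $\cA=\hU/(\Delta_1-\lambda_1)$ if $r=1$. If $M$ is a finitely generated torsion $\Lambda$-module, then $\cA\otimes_\Lambda M$ has dimension at most $4$ if $r=2$, and at most $1$ if $r=1$.
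\end{lemma}

\begin{proof}
We may assume $M=\Lambda/\Lambda\delta$ with $\delta\neq0$. By (F1), the image of $\delta$ in $\cA$ is non-zero. After scaling, it lies in the standard lattice $\cA^\circ$ and is non-zero modulo $\ell$. The graded ring of $\cA^\circ/\ell$ is a polynomial ring in $3r$ variables modulo a non-degenerate quadratic form. This is a domain of dimension $3r-1$, and dividing by the symbol of $\delta$ lowers the dimension.
\end{proof}

\subsection{Proof of Thm.\ \ref{thmB}}\label{sec:thmB}

Choose a congruence subgroup $\Gamma_0\subset\SL_2(K)$ contained in the arithmetic group of each connected component of the space of level $U_1(\n)$. Choose an odd split prime $\ell$ prime to its level, and take $r=2$. Let $\Gamma=\Gamma_0\cap G$, which is dense in $G$. Let $S_0$ consist of $\ell$ and the rational primes at which $\Gamma_0$ does not have full level.

Put $W_k=V_k\boxtimes V_k$. By restriction, each form $\pi$ of weight $k$ gives a non-zero class in $\h^1(\Gamma,W_k)\otimes\overline\Q_\ell$. For $\q\nmid S_0$, the $\SL_2$-Hecke operator attached to $\mathrm{diag}(\varpi_\q,\varpi_\q^{-1})$ acts on this class by $N(\q)(t_\q(\pi)+1)-1$. We let $\TT$ act through these operators.

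Let $M=\h_1(\Gamma,\Lambda)$ be completed homology. It is finitely generated over $\Lambda$ and has a commuting action of $\TT$. Non-trivial irreducible algebraic representations have no $G$-cohomology, so Emerton's spectral sequence \cite{Eme} gives Hecke-equivariant isomorphisms
\[
\h^1(\Gamma,V_k\boxtimes V_{k'})\cong\Hom_\Lambda(M,V_k\boxtimes V_{k'}),\qquad (k,k')\neq(0,0).
\]
For $k\neq k'$ there is no cuspidal cohomology \cite{Har}, so the left side has bounded dimension. By (F2), $M$ is torsion, as is well known \cite{CE}.

Put $N=\cA\otimes_\Lambda M$, so that $d(N)\le4$. The two Casimir elements agree on $W_k$. Hence each $\pi$ gives a non-zero $\hU$-linear map
\[
\phi_\pi:N\to W_k\otimes\overline\Q_\ell,\qquad \phi_\pi\circ T=T(\pi)\phi_\pi\quad(T\in\TT).
\]
For a set $\cS$ of forms, let $N_\cS$ be the image of $N$ under $(\phi_\pi)_{\pi\in\cS}$, and put $e(\cS)=e_4(N_\cS)$. The function $e$ is monotone and subadditive on unions. Write $Z(T)$ for the set of forms at which $T$ vanishes.

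\begin{lemma}\label{lem:e}
\begin{itemize}
\item[(i)] For $T\in\TT$ we have $e(\cS)=e(\cS\cap Z(T))+e(\cS\smallsetminus Z(T))$.
\item[(ii)] If $\cS$ is thick, then $e(\cS)>0$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The submodule $TN_\cS$ is isomorphic to $N_{\cS\smallsetminus Z(T)}$, and it lies in the kernel of $N_\cS\to N_{\cS\cap Z(T)}$. This gives one inequality, and subadditivity gives the other.

(ii) Put $m_k=m_k(\cS)$. The maps $\phi_\pi$ of a given weight are linearly independent, and the $W_k$ are absolutely simple and pairwise non-isomorphic. So $N_\cS$ surjects onto $\bigoplus_{k\le X}W_k^{m_k}$. Let $L$ be the image of $N_\cS^\circ$.

On $L$, each of the six Chevalley generators of $\g$ satisfies a monic integral polynomial of degree at most $2X+1$: the root vectors are nilpotent, and the Cartan generators are diagonalisable with integer eigenvalues in $[-X,X]$. So $L$ is spanned by ordered monomials of degree at most $12X$ applied to the generators. Thus $L/\ell$ is a quotient of $F_{12X}(N_\cS^\circ/\ell)$. If $e(\cS)=0$, it follows that
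\[
\sum_{k\le X}m_k(k+1)^2=O(X^3).
\]
Summing over dyadic intervals gives $\sum_{k\le X}m_k=O(X)$, so $\cS$ is not thick.
\end{proof}

\begin{proof}[Proof of Thm.\ \ref{thmB}]
Let $\mathcal{R}$ be the set of $T$ with $e(\cS\cap Z(T))>0$. By Lem.\ \ref{lem:e}(ii), it suffices to find a finite $\cS_0\subset\cS$ meeting $Z(T)$ for all $T\in\mathcal{R}$. We use induction on $e(\cS)$. If $e(\cS)=0$, then $\mathcal{R}$ is empty.

Suppose that for some $T_0$, both $\cS\cap Z(T_0)$ and $\cS\smallsetminus Z(T_0)$ have $e>0$. By Lem.\ \ref{lem:e}(i), both have smaller $e$ than $\cS$. The union of the finite sets attached to these two parts works, by subadditivity.

Otherwise $e(\cS\smallsetminus Z(T))=0$ for every $T\in\mathcal{R}$. As $N_\cS$ is Noetherian, there are $T_1,\dots,T_n\in\mathcal{R}$ with
\[
\sum_{T\in\mathcal{R}}TN_\cS=\sum_{j=1}^nT_jN_\cS.
\]
Since $e(\cS)>0$, the sets $\cS\smallsetminus Z(T_j)$ do not cover $\cS$. Choose $\pi\in\cS$ at which all the $T_j$ vanish. Projection to the $\pi$-coordinate kills the displayed module, so $T(\pi)=0$ for all $T\in\mathcal{R}$. We take $\cS_0=\{\pi\}$.
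\end{proof}

\subsection{Bounding the slope at one prime}

The same tools, now with $\ell=p$ and $r=1$, give a finiteness statement in which only one of the two slopes is bounded.

\begin{proposition}\label{prop:finite}
Let $k\geq1$. Then $\Epar$ has only finitely many points of weight $k$ with $s_2<k+1$. The same holds with $s_1$ in place of $s_2$.
\end{proposition}

\begin{proof}
Let $\cD_k$ be the locally analytic distributions of weight $k$ on $\Z_p$, and let $\cD_k^0$ be the dual of $\Q_p\langle z\rangle$. By (E3), each point gives an eigenclass in $\hc(Y,\cD_k\widehat\otimes\cD_k)$. Its image under
\[
\hc(Y,\cD_k\widehat\otimes\cD_k)\to\hc(Y,\cD_k\otimes V_k^*)\to\hc(Y,\cD^0_k\otimes V_k^*)\to\h^1(Y,\cD^0_k\otimes V_k^*)
\]
is non-zero, for the following reasons. The operator $U_{\pri_2}$ has slopes at least $k+1$ on the kernel of the first map, as in the proof of the control theorem \cite{BW19}. The second map is an isomorphism on finite slope parts \cite[Lem.\ 2.3.13]{Urb}. The third is injective because $\cD_k^0$ has no non-zero vector fixed by a non-trivial translation, so the boundary has no $\h^0$.

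Restrict to the components of $Y$. In the arithmetic group of each component, pass to a congruence subgroup $\Gamma\subset\SL_2(K)$ that is dense in the product of the first congruence subgroups at $\pri_1$ and $\pri_2$. It suffices to show that the image of $\h^1(\Gamma,\cD_k\otimes V_k)$ in $\h^1(\Gamma,\cD_k^0\otimes V_k)$ is finite-dimensional.

Let $G$, $\Lambda$ and $\hU$ refer to the prime $\pri_1$. The algebra $\hU$ acts on $\cD^0_k$. For $a=0,\dots,p-1$, the Dirac distribution $\delta_a$ generates the affinoid Verma module
\[
\cV_a=\Big\{\sum_nc_n\partial^n\delta_a:c_n\to0\Big\}\subset\cD_k^0,\qquad(\partial^n\delta_a)(f)=f^{(n)}(a).
\]
The moments of a locally analytic distribution on $a+p\Z_p$ about $a$ are $O(p^n)$, and $p^n/n!\to0$. Since $G$ preserves each $a+p\Z_p$, the map $\cD_k\to\cD_k^0$ factors $G$-equivariantly through $\bigoplus_a\cV_a$. It therefore suffices to bound $\h^1(\Gamma,\cV_a\otimes V_k)$. Conjugating by a translation, we may take $a=0$; write $\cV=\cV_0$.

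Put $M=\h_1(\Gamma,\Lambda\otimes V_k)$. As $k\geq1$, we have $\h_0(\Gamma,\Lambda\otimes V_k)=0$. So $\h^1(\Gamma,P\otimes V_k)=\Hom_\Lambda(M,P)$ for every $\Lambda$-module $P$. Taking $P=V_{k'}$ with $k'\neq k$, we see from \cite{Har} and (F2) that $M$ is torsion. Let $\cA$ be the quotient of $\hU$ by the central character of $\cV$. By Lem.\ \ref{lem:dim}, the module $N=\cA\otimes_\Lambda M$ has dimension at most $1$.

Let $\phi_1,\dots,\phi_m:N\to\cV$ be linearly independent, and let $N'\subset\cV^m$ be their joint image. It is closed, being a submodule of a finitely generated $\hU$-module. The Cartan generator acts on the orthonormal basis $\partial^n\delta_0$ with distinct integer eigenvalues. By Mahler's theorem, $N'$ is stable under all continuous functions of this operator, and so it is the closed span of its weight spaces (compare \cite{AW14}). These have the form $E_n\otimes\partial^n\delta_0$ with $E_n\subset\Q_p^m$.

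Applying $\partial$ shows that the $E_n$ increase. Their union is $\Q_p^m$, since the $\phi_j$ are independent. Thus $N'$ has finite codimension in $\cV^m$, and $m=e_1(N')\le e_1(N)$.
\end{proof}

\section{Slopes along a component}\label{sec:slopes}

In \S\S\ref{sec:slopes}--\ref{sec:rigidity}, let $p$ and $\cI$ be as in Thm.\ \ref{thmC}. Constants may depend on both. We write $A\asymp B$ if $A/B$ lies between two positive constants.

\subsection{Functions on the Berkovich curve}

Let $\mathcal{X}$ be the Berkovich curve over $\C_p$ attached to the normalisation of $\cI$, and view $\DD$ as a Berkovich disc. By (E1), the map $w:\mathcal{X}\to\DD$ is open and locally finite, and the sets
\[
\{s_1+s_2\le h,\ v(w)\geq\varepsilon\}
\]
are compact. So a path in $\DD$ can be lifted from any starting point for as long as the slopes stay bounded.

The Gauss point of a closed disc of radius $p^{-t}$ has \emph{depth} $t$. Let $\xi$ be the Gauss point of $\{v(w)\geq1\}$. A path is \emph{monotone} if its depth is monotone. An \emph{edge} is a short monotone segment in $\DD$, or a lift of one to $\mathcal{X}$, on which the valuations under discussion are linear. A prime denotes the derivative with respect to depth.

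Put $d_\kappa=v(w-w_\kappa)$. On an edge, $d_\kappa'=1$ if $w_\kappa$ lies in the disc below the edge, and $d_\kappa'=0$ otherwise. For an integer $N\geq1$ define
\[
H=H_N=\sum_{\kappa<N}d_\kappa,\qquad t_N=\max_{\kappa<N}d_\kappa .
\]
If $v(w)<1$, then $H=Nv(w)$. By \eqref{eq:distance}, if $v(w)\geq1$ then
\begin{equation}\label{eq:H}
N\le H\le\tfrac{p}{p-1}N+O(t_N+\log N),
\end{equation}
and the upper bound is an equality once $t_N>1+\log_pN$.

By \eqref{eq:distance} again, the $\kappa$ with $w_\kappa$ below a given edge form a residue class modulo a power of $p$, or the empty set. So for an interval $I\subset[0,N)$,
\begin{equation}\label{eq:interval}
\sum_{\kappa\in I}d_\kappa'=\frac{|I|}{N}H'+O(1),\qquad\text{and hence}\qquad\sum_{\kappa\in I}d_\kappa=\frac{|I|}{N}H+O(t_N).
\end{equation}
The error in the first formula is zero if $H'=0$ or if the depth is less than $1$.

\begin{lemma}[Minimum principle]\label{lem:min}
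Let $U\subset\mathcal{X}$ be open and relatively compact. Let $f_1,\dots,f_m$ be non-zero analytic functions with no zero on $\partial U$. Away from their zeros, let $u$ be a $C^1$ function of $v(f_1),\dots,v(f_m)$. Suppose that $u$ is concave on each edge of $U$, and is eventually non-decreasing along the path to each zero in $U$. Then $\inf_Uu\geq\inf_{\partial U}u$.
\end{lemma}

\begin{proof}
By the slope formula \cite[\S5]{BPR}, the $v(f_j)$ factor through the retraction onto a finite graph with one infinite leg for each zero, and their outgoing slopes at any point of $U$ sum to zero. By the chain rule the same holds for $u$. The condition on the legs ensures that the infimum over the closure of $U$ is attained. If it is attained in $U$, then all outgoing derivatives vanish there, and by concavity $u$ is constant on the adjacent edges. Continuing in this way we reach $\partial U$.
\end{proof}

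In particular, each $s_i$ is either identically zero or everywhere positive. In the second case, (G3) and continuity show that at every $z\in\mathcal{X}$, the value $s_i(z)$ is one of the ghost slopes $\sigma_n(w(z))$ at $\pri_i$.

\subsection{Variation of a slope}

Here $s$ denotes either of $s_1,s_2$, and $\nu=s/\min(1,v(w))$. The statements about $s$ are trivial when $s$ is identically zero, so in the proofs we assume it is positive.

From the definition of $g_n$,
\begin{equation}\label{eq:raw}
y_n-y_{n-1}=\sum_{\kappa\in I_n^+}d_\kappa-\sum_{\kappa\in I_n^-}d_\kappa,
\end{equation}
where $I_n^+$ is defined by $a_\kappa<n\le\frac{a_\kappa+b_\kappa}2$, and $I_n^-$ by $\frac{a_\kappa+b_\kappa}2<n\le b_\kappa$. By (G1) these are intervals. Up to $O(1)$, they are $[n,\frac{p+1}2n]$ and $[\frac{p+1}{2p}n,n]$. Thus
\begin{equation}\label{eq:degree}
|I_n^+|-|I_n^-|=\frac{(p-1)^2}{2p}\,n+O(1).
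\end{equation}

\begin{lemma}\label{lem:linear}
Uniformly for $w\in\DD$ and $n\geq1$, we have $1+\sigma_n(w)/\min(1,v(w))\asymp n$.
\end{lemma}

\begin{proof}
If $v(w)<1$, then every $d_\kappa$ equals $v(w)$, so $\sigma_n(w)=v(w)\sigma_n(\xi)$. Assume $v(w)\geq1$. Then $y_n\geq\deg g_n$, which grows quadratically by \eqref{eq:degree}. This gives the lower bound.

For the upper bound we may assume $n$ is large. Among the $O(n)$ indices $\kappa$ occurring in $g_{2n}$ or $g_{4pn}$, let $\kappa_0$ maximise $d_\kappa(w)$. The others satisfy $d_\kappa\le1+v(\kappa-\kappa_0)$, so their sum is $O(n)$. By (G1), one of $m=2n$ and $m=4pn$ has $\mu_m(\kappa_0)=0$. For this $m$ we get $y_m=O(n^2)$, and $\sigma_n\le y_m/(m-n)=O(n)$.
\end{proof}

\begin{lemma}\label{lem:derivative}
There is a constant $C_*$ such that the following hold on every edge of $\mathcal{X}$.
\begin{itemize}
\item[(i)] If $\nu+1\le N/C_*$, then $|s'-sH'/H|\le C_*$. The left side is zero if $H'=0$ or if the depth is less than $1$.
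\item[(ii)] If the depth is at least $1$, then $s'=0$ unless some $w_\kappa$ with $(s+1)/C_*\le\kappa+1\le C_*(s+1)$ lies below the edge.
\end{itemize}
\end{lemma}

\begin{proof}
After subdividing the edge, $s$ is the slope of a fixed segment of the Newton polygon. So it is the average of \eqref{eq:raw} over a fixed range of $n$. By Lem.\ \ref{lem:linear}, all these $n$ satisfy $n\asymp\nu+1$, and so every $\kappa\in I_n^\pm$ has $\kappa+1\asymp\nu+1$. This proves (ii).

In (i), it shows that $I_n^\pm\subset[0,N)$. By \eqref{eq:interval} there is a constant $\gamma$ on the edge with $s'=\gamma H'+O(1)$ and $s=\gamma H+O(t_N)$. Hence
\[
s'-sH'/H=O(1+t_NH'/H).
\]
If $H'\neq0$, then $t_N$ is the depth. In that case $H\geq t_NH'$, because $H'$ decreases with depth and $H$ tends to $0$ at depth $0$. The cases of vanishing follow from the sentence after \eqref{eq:interval}.
\end{proof}

\begin{lemma}\label{lem:paths}
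\begin{itemize}
\item[(i)] Along a lift of a monotone path on which $t_N\le T$ and $\nu+1\le N/C_*$, the ratio $s/H$ changes by $O(T/N)$.
\item[(ii)] Let $D\subset\{v(w)\geq1\}$ be a disc containing at most one $w_\kappa$ with $\kappa<N$. Let $\Omega\subset w^{-1}(D)$ be connected and contain a point with $s+1\le N/(2C_*^3)$. Then $s+1$ varies by a bounded factor on $\Omega$. If $D$ contains no such $w_\kappa$, then $s$ is constant on $\Omega$.
\item[(iii)] Every monotone path in $\DD$ lifts from any starting point, and $\nu+1$ changes by a bounded factor along any lift.
\end{itemize}
\end{lemma}

\begin{proof}
(i) We have $(s/H)'=(s'-sH'/H)/H$. This is zero at depth less than $1$, is zero where $H'=0$, and is otherwise $O(1/N)$. The part of the path where $H'\neq0$ has length at most $T$.

(ii) By Lem.\ \ref{lem:derivative}(ii), as long as $s+1\le N/C_*$, the function $s$ can vary only while $s+1$ lies within a factor $C_*$ of $\kappa+1$.

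(iii) Take $N$ to be a large constant multiple of the initial value of $\nu+1$. Apply (i) and \eqref{eq:H} to the part of the path of depth at most $2+\log_pN$, and apply (ii) to the rest. This bounds $\nu+1$ above by a constant times its initial value. Reversing the path gives the lower bound. As both slopes stay bounded, the lift exists.
\end{proof}

The function $\nu$ is locally constant over $\{v(w)<1\}$. So every point of $\mathcal{X}$ is joined to a point over $\xi$ at which each $\nu_i+1$ has the same order of magnitude.

\subsection{Slopes near a classical weight}

Let $D_\kappa$ be the closed disc $\{d_\kappa\geq\lfloor\kappa^{1/3}\rfloor\}$.

\begin{lemma}\label{lem:disc}
Let $\kappa$ be large, let $\Omega$ be a connected component of $w^{-1}(D_\kappa)$, and let $z\in\Omega$.
\begin{itemize}
\item[(i)] If $1.1\,k/(p+1)\le s(z)\le0.9\,k$, then $s\le k$ on $\Omega$, and $s=k/2$ wherever $d_\kappa\geq k/2$.
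\item[(ii)] If $s(z)\le0.9\,k/(p+1)$, then $s$ is constant on $\Omega$.
\end{itemize}
\end{lemma}

\begin{proof}
By Lem.\ \ref{lem:linear}, the slopes at most $k$ depend only on the $y_n$ with $n\le C\kappa$, for a constant $C$. Write $a=a_\kappa$, $b=b_\kappa$, and $t=d_\kappa(w)$ for $w\in D_\kappa$. For these $n$, \eqref{eq:distance} gives
\[
y_n(w)=y_n^0+\mu_n(\kappa)\,t,
\]
with $y_n^0$ as in (G2). By \eqref{eq:distance}, \eqref{eq:raw} and \eqref{eq:degree},
\[
y_n^0-y_{n-1}^0=\tfrac{p-1}2\,n+O(\log\kappa).
\]

It follows that the convex hull over $[0,a]$ has slopes at most $k/(p+1)+O(\log\kappa)$, and the hull over $[b,C\kappa]$ has slopes at least $pk/(p+1)-O(\log\kappa)$. Neither depends on $w$.

Let $\tau_j$ be the slopes of the hull of the $y_n^0$ over $[a,\frac{a+b}2]$. They are at least $k/(p+1)-O(\log\kappa)$. By the symmetry (G2), the hull of the $y_n(w)$ over $[a,b]$ has slopes
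\[
\min(\tau_j+t,\ k/2)\qquad\text{and}\qquad k-\min(\tau_j+t,\ k/2).
\]
As $t$ is much larger than $\log\kappa$, these middle slopes are separated from the other two groups by gaps that do not depend on $w$. So the three hulls join to form the Newton polygon.

By connectedness, $s$ stays in one group on $\Omega$. In (i) this is the middle group, since $p\geq11$.  In (ii) it is the lowest group, which is a finite set independent of $w$.
\end{proof}

\subsection{Comparing the two primes}

\begin{proposition}\label{prop:match}
There is a constant $C$ such that $s_1\le\frac32s_2+C$ and $s_2\le\frac32s_1+C$ at every point over $\xi$. Both slopes are unbounded on the fibre over $\xi$, and $\nu_1+1\asymp\nu_2+1$ on $\mathcal{X}$.
\end{proposition}

\begin{proof}
By symmetry, for the first assertion we may suppose that some $z$ over $\xi$ has $s_1(z)=\sigma$ large and $s_2(z)\le\frac23\sigma$. Write $\theta=p/(p-1)$.

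\emph{Step 1: increasing the ratio.} Choose $\kappa$ with $k/(p+1)=\frac56\theta\sigma+O(1)$, and lift the path from $\xi$ to the Gauss point of $D_\kappa$, starting at $z$. Apply Lem.\ \ref{lem:paths}(i) and \eqref{eq:H}, with $N$ a large multiple of $\sigma$. At the endpoint, each $s_i$ equals $\theta s_i(z)+O(\sigma^{1/3})$. So Lem.\ \ref{lem:disc}(i) applies to $s_1$, and Lem.\ \ref{lem:disc}(ii) applies to $s_2$.

The corresponding component $\Omega$ over $D_\kappa$ is therefore compact. On it $s_2$ is constant, and $s_1$ takes the value $k/2$. By the maximum principle, $s_1\geq k/2$ at some point of $\Omega$ over the Gauss point of $D_\kappa$. Lifting the path back up from there, we find $z'$ over $\xi$ with
\[
s_1(z')\geq\tfrac5{12}(p+1)\sigma-O(\sigma^{1/3})\geq4\sigma,\qquad s_2(z')=s_2(z)+O(\sigma^{1/3}).
\]
Iterating, we obtain points over $\xi$ at which $s_1/(s_2+1)$ is arbitrarily large.

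\emph{Step 2: freezing the second slope.} Let $z$ be such a point, and put $h=s_2(z)+1$. Let $p^a$ be the least power of $p$ exceeding a suitably large constant multiple of $h$. Let $D$ be the closed disc of radius $p^{-a-1}$ about $w_{p^a-1}$. It contains $w_\kappa$ exactly when $\kappa\equiv-1\pmod{p^a}$.

Lift the path from $\xi$ to the Gauss point of $D$, starting at $z$, and let $\Omega$ be the component of $w^{-1}(D)$ containing the endpoint. By Lem.\ \ref{lem:paths}(ii) and (iii), $s_2$ is constant on $\Omega$.

Choose a weight $k\geq1$ in $D$ with $k+1>s_2$. By Prop.\ \ref{prop:finite}, $\Omega$ has finitely many points of this weight. Every point of $\Omega$ is joined to one of them by lifts of two monotone paths. So $s_1$ is bounded on $\Omega$, by Lem.\ \ref{lem:paths}(iii), and $\Omega$ is compact.

Let $\sigma$ now be the maximum of $s_1$ on $\Omega$. It is attained at a point over the Gauss point of $D$. Since $\sigma/h$ is as large as we like, there is $w_\kappa\in D$ with $4\sigma\le k\le6\sigma$, and $D_\kappa\subset D$. Lift the path from the Gauss point of $D$ to that of $D_\kappa$, starting at the maximum. By Lem.\ \ref{lem:paths}(i) and \eqref{eq:H}, we have $0.99\,\sigma\le s_1\le1.11\,\sigma$ at the endpoint. Then Lem.\ \ref{lem:disc}(i) gives a point of $\Omega$ with $s_1=k/2\geq2\sigma$. This contradiction proves the first assertion.

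Together with Lem.\ \ref{lem:paths}(iii), it gives $\nu_1+1\asymp\nu_2+1$. If the slopes were bounded over $\xi$, then $\nu_1$ and $\nu_2$ would be bounded on $\mathcal{X}$. The maximum principle on the compact set $\{v(w)\geq\varepsilon\}$ would then give $s_i=O(\varepsilon)$ for all $\varepsilon>0$. This is impossible, as $\cI$ is non-ordinary.
\end{proof}

\section{Rigidity at $p$}\label{sec:rigidity}

From now on $s=s_1$ and $\nu=\nu_1$. We study the function
\[
F=c_2\alpha_1^2-c_1\alpha_2^2,\qquad\text{which satisfies } v(F)\geq0 .
\]

\subsection{Steinberg points}

\begin{lemma}\label{lem:steinberg}
Let $\kappa$ be large, and let $z\in\mathcal{X}$ lie over $w_\kappa$ with $s_1(z)=s_2(z)=k/2$. Then $F/(w-w_\kappa)$ is analytic near $z$.
\end{lemma}

\begin{proof}
By (E2), $z$ is classical. It is cuspidal, since its residual representation is irreducible. If $\pi_{\pri_i}$ were unramified, its Hecke roots would have valuations $k/2$ and $k/2+1$, contradicting (G4). So both local components are twists of the Steinberg representation.

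Their Iwahori invariants are one-dimensional. Hence each $U_{\pri_i}$ acts on the classical generalised eigenspace by a scalar with square $c_ip^k$, and $F$ acts on it as zero. By (E2) and (E3), the operator $F$ on the localisation of $\cM$ at $z$ is divisible by $w-w_\kappa$ in the endomorphism ring. So $F/(w-w_\kappa)$ is integral over the local ring of weight space, and is therefore analytic on the normalisation.
\end{proof}

\subsection{A barrier function}

Fix a large constant $A$. We say $z\in\mathcal{X}$ is \emph{shallow} if $t_N(w(z))\le\sqrt N$ for $N=\lceil A\nu(z)\rceil$.

\begin{proposition}\label{prop:barrier}
There are constants $\delta>0$ and $C_0$ with the following property. Suppose that $F\neq0$, and that
\[
\psi=v(F)-Ms+M'
\]
is non-negative on $\mathcal{X}$ for some real numbers $M,M'$. Then $\psi(z_0)\geq\delta s(z_0)$ at every shallow point $z_0$ with $\nu(z_0)\geq C_0$.
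\end{proposition}

\begin{proof}
Put $N=\lceil A\nu(z_0)\rceil$, $H=H_N$, $x=s/H$ and $x_0=x(z_0)$. By \eqref{eq:H}, $1/(2A)\le x_0\le1/A$. Again let $\theta=p/(p-1)$. Define
\[
I=\{\kappa:|k/2-\theta x_0N|\le x_0N/100\}.
\]
This is an interval in $[0,N)$ with $|I|\asymp N$.

Let $C_1=8C_*^2+8$, and let $\eta>0$ be a constant that is small in terms of $A$ and $C_1$. Put $\beta'=(C_1+4)\eta$, and define $\beta$ by
\[
\beta|I|-\beta'(N-|I|)=\eta^2N.
\]
Then $0<\beta\le1$. Define
\[
P=\beta\sum_{\kappa\in I}d_\kappa-\beta'\sum_{\kappa<N,\ \kappa\notin I}d_\kappa+C_1\sum_{\kappa<N}\frac{d_\kappa^2}{N+d_\kappa},\qquad B=P-\frac{(s-x_0H)^2}{H}.
\]
The last term of $B$ confines us to slopes close to that of $z_0$. The quadratic terms of $P$ make up for its concavity. The linear terms of $P$ cut off the weights at which we do not control the zeros of $F$.

Where $t_N\le\sqrt N$ we have $t_N\le H/\sqrt N$. There \eqref{eq:interval} gives $P=\eta^2H+O(t_N)$, and so
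\begin{equation}\label{eq:shallow}
B=H\cdot\big(\eta^2+O(N^{-1/2})-(x-x_0)^2\big).
\end{equation}
In particular, for $C_0$ large,
\begin{equation}\label{eq:start}
B(z_0)\geq\tfrac12\eta^2H(z_0)\geq\tfrac12\eta^2s(z_0).
\end{equation}
For small $\varepsilon>0$, let $U$ be the connected component of $\{B>0,\ v(w)>\varepsilon\}$ containing $z_0$. We include in $U$ any point over a $w_\kappa$ that ends a path in $U$.

\emph{Step 1: the shape of $U$.} By \eqref{eq:shallow}, we have $|x-x_0|\le2\eta$ at points of $U$ with $t_N\le\sqrt N$. Every other point lies over one of the disjoint open discs $\{d_\kappa>\sqrt N\}$ with $\kappa<N$.

Suppose $\kappa\notin I$. At a point with $d_\kappa=t>\sqrt N$,
\[
B\le P\le3\eta^2N-\beta'(t-\sqrt N)+C_1t^2/N.
\]
This is negative for $t=\eta N$. As $U$ is connected, we have $d_\kappa<\eta N$ on $U$. The inequality $B>0$ then gives $|s-x_0H|=O(\eta N)$ on this part of $U$.

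Suppose $\kappa\in I$. Each point of $U$ over the open disc is joined, inside $U\cap w^{-1}(D_\kappa)$, to a point $z$ over its boundary point. There $|x-x_0|\le2\eta$ and $H=\theta N+O(\sqrt N)$. So $s_1(z)$ is within two per cent of $k/2$.

Lift the path from $w(z)$ to $\xi$. By Lem.\ \ref{lem:paths}(i) and Prop.\ \ref{prop:match}, $s_2(z)$ lies in $[0.3\,k,\,0.8\,k]$. So Lem.\ \ref{lem:disc}(i) applies to both slopes. On this part of $U$ they are at most $k$, and they equal $k/2$ once $d_\kappa\geq k/2$. In particular, Lem.\ \ref{lem:steinberg} applies at every point of $U$ over $w_\kappa$.

In all cases $\nu\le4x_0N$ on $U$. So Lem.\ \ref{lem:derivative}(i) applies throughout $U$, as $A$ is large. By Prop.\ \ref{prop:match}, $U$ is relatively compact.

\emph{Step 2: $B$ is convex on the edges of $U$.} Consider an edge at depth $t$, and put $E=s'-sH'/H$. Direct calculation gives
\[
B''=\frac{2C_1N^2H'}{(N+t)^3}-\frac{2E^2}{H}.
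\]
If $H'=0$ or $t<1$, then $E=0$. If $H'\geq1$ and $1\le t\le N$, then the first term is at least $C_1/(4N)$, while the second has size at most $2C_*^2/N$.

If $H'\geq1$ and $t>N$, then by Step 1 the edge lies above a single $w_\kappa$, with $\kappa\in I$, and $s=k/2\le N$ is constant. So $E=-s/H$ and $H\geq(N+t)/2$. The second term then has size at most $16N^2/(N+t)^3$. In each case $B''\geq0$.

\emph{Step 3: comparison.} Let $u=(C_1+1)\psi-B$. It is concave on edges, by Step 2.

Along the path to a point over $w_\kappa$ with $\kappa\in I$, the derivative of $B$ increases to $\beta+C_1-x_0^2\le C_1+1$. By Lem.\ \ref{lem:steinberg}, the derivative of $\psi$ is eventually at least $1$. So $u$ is eventually non-decreasing there. The same is clear at the other zeros of $F$.

On $\partial U$, either $B=0$, or $v(w)=\varepsilon$ and $B\le2\eta^2N\varepsilon$. As $\psi\geq0$, Lem.\ \ref{lem:min} gives $u(z_0)\geq-2\eta^2N\varepsilon$. Let $\varepsilon\to0$ and use \eqref{eq:start}. This proves the proposition, with $\delta=\eta^2/(2C_1+2)$.
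\end{proof}

\subsection{Proof of Thm.\ \ref{thmC}}

Suppose $F\neq0$. Let $C_2$ be a sufficiently large constant. We show that if
\begin{equation}\label{eq:boot}
v(F)\geq M(s-C_2)\quad\text{on }\mathcal{X}
\end{equation}
holds for some $M\geq0$, then it holds for $M+\delta$. Put $\psi=v(F)-M(s-C_2)\geq0$. We must check that $\psi\geq\delta(s-C_2)$ at each point $z$.

If $s(z)\le C_2$ this is clear. If $s(z)>C_2$ and $z$ is shallow, it follows from Prop.\ \ref{prop:barrier}. So suppose that $s(z)>C_2$ and $z$ is not shallow. Then $v(w(z))\geq1$.

Let $N=\lceil A'\nu(z)\rceil$, where $A'$ is a constant much larger than $A$. As $C_2$ is large, $w(z)$ lies in a disc $D=\{d_\kappa\geq\lfloor N^{1/3}\rfloor\}$ with $\kappa<N$. This disc contains no other $w_{\kappa'}$ with $\kappa'<N$. Let $\Omega$ be the component of $w^{-1}(D)$ through $z$.

By Lem.\ \ref{lem:paths}(ii), we have $s\asymp s(z)$ on $\Omega$, with constants independent of $A'$. So $\Omega$ is compact, by Prop.\ \ref{prop:match}. Its points $z'$ over the Gauss point of $D$ satisfy $\nu(z')\geq C_0$ and $N^{2/3}\le\lceil A\nu(z')\rceil\le N$. They are therefore shallow, and $\psi-\delta s\geq0$ at each of them. By Lem.\ \ref{lem:min}, the same holds on $\Omega$. This proves the claim.

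Now \eqref{eq:boot} holds for $M=0$, and so for arbitrarily large $M$. Thus $F$ vanishes on the open set $\{s>C_2\}$, which is non-empty by Prop.\ \ref{prop:match}. This is a contradiction, so $F=0$.

Hence $(\alpha_1/\alpha_2)^2=c_1/c_2$, and $\alpha_1/\alpha_2$ is constant by connectedness. At a classical point unramified at $p$, the ratio of the Hecke roots at $\pri_i$ is $\alpha_i^2/(c_ip^{k+1})$. This does not depend on $i$, so $t_{\pri_1}=t_{\pri_2}$. The slope is unbounded by Prop.\ \ref{prop:match}. \qed

\section{Base-change for almost all primes}\label{sec:proofA}

\subsection{Counterexamples give thick sets}

\begin{proposition}\label{prop:thick}
Let $p$ and $\cI$ be as in Thm.\ \ref{thmC}, and suppose that $\cI$ is not a twist of base-change. Let $n\geq1$. Then for all sufficiently large $k\equiv k_0\pmod{p-1}$, there are at least $n$ genuine forms of weight $k$ and level $\n$ that satisfy $t_{\pri_1}=t_{\pri_2}$ and have distinct values of $t_{\pri_1}$.
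\end{proposition}

\begin{proof}
By Prop.\ \ref{prop:match}, we can choose $n$ points over $\xi$ whose slopes are large and have large successive ratios. Lift the path from $\xi$ to $w_\kappa$, starting at each of them. By Lem.\ \ref{lem:paths}(iii), we get $n$ points over $w_\kappa$ with distinct positive slopes, bounded independently of $\kappa$.

For large $\kappa$ these points are classical and cuspidal, with slope less than $k/2$. So they come from forms of level $\n$. They are not CM, since the Hecke roots of a CM form at $\pri_1$ have valuation $0$, $(k+1)/2$ or $k+1$. They satisfy $t_{\pri_1}=t_{\pri_2}$, by Thm.\ \ref{thmC}. Their values of $t_{\pri_1}$ are distinct, as $v(t_{\pri_1})=2s-k-1$.

It remains to show that only finitely many of these points, as $\kappa$ varies, fail to be genuine. Suppose instead that there are infinitely many points $z_j$ whose forms satisfy $\pi_j^c\cong\pi_j\otimes\psi_j$. The characters $\psi_j$ have finite order and bounded conductor, and are unramified at $p$. Passing to a subsequence, we may assume they all equal one character $\psi$.

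By \S\ref{sec:forms}, $\psi=\varphi^c/\varphi$ with $\varphi$ of finite order. Multiplying $\varphi$ by a Dirichlet character composed with the norm, we may assume it is unramified at $p$. Then $\pi_j\otimes\varphi^{-1}$ is the base-change of a newform whose level divides a fixed integer $M$ prime to $p$. As $s_1=s_2<k/2$ at $z_j$, the refinements at $\pri_1$ and $\pri_2$ come from the same Hecke root of this newform. So $z_j=\BC(x_j)\otimes\varphi$ for a point $x_j$ of the eigencurve of tame level $M$.

The $x_j$ have integer weights and bounded slopes. They lie in a quasi-compact subset, so infinitely many of them lie on a single component $\cJ$. By interpolation \cite[Thm.\ 3.2.1]{JN}, both $\cI$ and $\cJ$ have finite maps to a Bianchi eigenvariety of sufficiently divisible tame level. The first forgets some Hecke operators, and the second is base-change followed by the twist by $\varphi$. The images are irreducible closed curves with infinitely many common points in a quasi-compact set, so they coincide. Thus $\cI$ is a twist of base-change, contrary to our assumption.
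\end{proof}

In particular, if such an $\cI$ exists, the number of genuine forms of level $\n$ and weight at most $X$ is not $O(X)$. This justifies the remark after Thm.\ \ref{thmA}.

\subsection{Proof of Thm.\ \ref{thmA}}

Apply Thm.\ \ref{thmB} to the set of all genuine forms of level $\n$. We obtain genuine forms $\pi_1,\dots,\pi_r$, where possibly $r=0$. They depend only on $K$ and $\n$.

Let $p\geq11$ be split, prime to $\n$ and not in $S_0$. Suppose that $\Epar$ has a non-ordinary very generic component that is not a twist of base-change. By Prop.\ \ref{prop:thick}, the element $t_{\pri_1}-t_{\pri_2}\in\TT$ vanishes on a thick set of genuine forms. Hence $t_{\pri_1}(\pi_j)=t_{\pri_2}(\pi_j)$ for some $j$. By Lem.\ \ref{lem:density}, the primes with this property have density zero. \qed

\end{document}
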